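\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
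\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\Ip}{Im}

\begin{document}

\title{The random Schr\"odinger equation: an almost sure long time limit\\ in slowly decorrelating potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behavior of the Schr\"odinger equation in $\R^d$, $d\ge2$, with a Gaussian Markov potential of arbitrary strength, whose correlations may decay as an arbitrarily small power of distance and time. For almost every realization of the potential, the Wigner transform of the solution, viewed on the scales $x\sim t^{9/8}$ and $k\sim t^{1/4}$, converges to a deterministic law built from a Bessel process of dimension $d/2$. This gives the exact almost sure asymptotics of all spatial moments and Sobolev norms. The convergence is uniform in the coupling constant: it sets in as soon as the time is large compared with the kinetic time, and holds at all later times. The exponents do not depend on the decay of the correlations. The main tool is an operator norm bound for time integrals in the Heisenberg picture, which requires no spectral gap.
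\end{abstract}

\section{Introduction}

We study the Schr\"odinger equation
\begin{equation}\label{eq:sch}
i\partial_t\phi+\frac12\Delta\phi-\eps V(t,x)\phi=0,\qquad \phi(0,x)=\ell^{d/2}\phi_0(\ell x),\qquad x\in\R^d,
\end{equation}
with a random potential $V$. Here $\eps>0$ is the coupling constant, $\|\phi_0\|_{L^2}=1$, and $\ell\in(0,1]$ sets the frequency of the initial condition. When $V$ decorrelates slowly, the limit $\eps\to0$ is understood in several time windows. The first effect of the medium appears at an anomalous time $\eps^{-\kappa}$, where $\kappa<2$ depends on the decay of the correlations. At that time the wave acquires a fractional Brownian phase if $\ell=1$, as shown by Bal, Komorowski and Ryzhik~\cite{BKR}. Gu and Ryzhik~\cite{GR} found that for $\ell\ll1$ the limit can be either random or deterministic, and that in the second case mass leaves the initial band of frequencies. Later the wave loses coherence~\cite{Go2}, and at the kinetic time $\eps^{-2}$ its energy density obeys a radiative transport equation~\cite{Go1}. These results do not say where the mass eventually goes, or what the wave does in a given medium, with $\eps$ fixed, as $t\to\infty$. We answer both questions, by describing the phase space distribution of the solution for all $t\gg\eps^{-2}$, whether or not $\eps$ is small.

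We use the model of the medium from~\cite{BKR,GR}. The potential $V(t,x)=\int e^{ip\cdot x}\tilde V(t,dp)$ is a real centered stationary Gaussian field with
\begin{equation}\label{eq:cov}
\E\{V(t,x)V(s,y)\}=\int_{\R^d}e^{ip\cdot(x-y)-\g(p)|t-s|}\nu(dp),
\end{equation}
where
\[
\nu(dp)=\frac{a(p)}{|p|^{2\gamma+d-2}}\frac{dp}{(2\pi)^d},\qquad \g(p)=\mu|p|^{2\beta},\quad \mu>0.
\]
The cut-off $a\ge0$ is even and bounded, and is bounded away from zero near the origin. We choose the unit of length so that $a$ is supported in the unit ball, and assume that the functions $\omega\mapsto a(\rho\omega)$, $0<\rho\le1$, form a bounded set in $C^\infty(\Sph)$. The last condition is automatic if $a$ is smooth or radial. Throughout the paper,
\begin{equation}\label{eq:range}
d\ge2,\qquad \gamma<1,\qquad \beta\ge0,\qquad \gamma+\beta<2.
\end{equation}
The two upper bounds say that $\nu$ and $|p|^2\g(p)^{-1}\nu(dp)$ are finite measures. The range \eqref{eq:range} contains all the slowly decorrelating exponents $0<\gamma,\beta<1$, $\gamma+\beta>1$ of~\cite{GR}. It also contains rapidly decorrelating media, such as $\beta=0$, $\gamma=1-d/2$.

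\subsubsection*{The expected scales}

The scales can be guessed by thinking of a fast particle with momentum $k$. Set
\[
\sigma^2=\int\g(p)\nu(dp).
\]
The energy of the particle changes only through the time dependence of the potential. Over short times $V$ moves like a Brownian motion with variance $2\sigma^2t$, so the energy should diffuse with the constant diffusivity $\eps^2\sigma^2$. The dynamics preserves the phase space volume, whose density at energy $E$ is proportional to $E^{d/2-1}$. This suggests that the energy is a Bessel process of dimension $d/2$, and that
\[
|k|\sim\eps^{1/2}t^{1/4}.
\]
The direction of $k$ changes faster. The momentum diffuses with the matrix $\eps^2D(k)$, where
\begin{equation}\label{eq:D}
D(k)=\pi\int\delta(k\cdot p)\,p\otimes p\,\nu(dp)
\end{equation}
is of order $|k|^{-1}$. The direction is thus forgotten in a time $\eps^{-2}|k|^3$, the spatial diffusivity is of order $\eps^{-2}|k|^5$, and
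\[
|x|\sim\eps^{1/4}t^{9/8}.
\]
It is not obvious that this picture applies to \eqref{eq:sch}. The wave starts at low frequencies, where it may be strongly coupled to the medium. The total scattering rate may be infinite, and the long waves of the potential have an arbitrarily long memory.

\subsection*{The main result}

The matrix $D(e)$ is smooth in $e\in\Sph$, satisfies $D(e)e=0$, and is positive definite on $e^\perp$. Hence
\[
\cS=\dv_{\Sph}\big(D(e)\nabla_{\Sph}\big)
\]
is a self-adjoint elliptic operator on the sphere. Let $\chi:\Sph\to\R^d$ solve $-\cS\chi=e$, and set
\begin{equation}\label{eq:A}
A=\frac1{|\Sph|}\int_{\Sph}e\otimes\chi(e)\,de.
\end{equation}
An integration by parts shows that $A$ is symmetric and positive definite. If $a$ is radial, then $D(e)=D_0(I-e\otimes e)$ and $A=I/(d(d-1)D_0)$.

Let $B$ and $B'$ be independent standard Brownian motions in $\R$ and $\R^d$, and let
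\begin{equation}\label{eq:sde}
dY_\tau=4d\sigma^2\,d\tau+\sqrt{32\sigma^2Y_\tau}\,dB_\tau,\qquad dX_\tau=Y_\tau^{5/8}\sqrt{2A}\,dB'_\tau,\qquad X_0=0,\quad Y_0=0.
\end{equation}
Thus $Y/(8\sigma^2)$ is a squared Bessel process of dimension $d/2$. With $\bar e$ independent and uniform on $\Sph$, put
\[
\bar x=X_1,\qquad \bar k=Y_1^{1/4}\bar e.
\]
The density of $\bar k$ is proportional to $\exp\{-|k|^4/(16\sigma^2)\}$. The law of $\bar x$ is a mixture of Gaussians with covariance $2A\int_0^1Y_\tau^{5/4}d\tau$.

Let $W(t,x,k)=(2\pi)^{-d}\int e^{-ik\cdot y}\phi(t,x+\frac y2)\bar\phi(t,x-\frac y2)\,dy$ be the Wigner transform, and set
\[
\la g\ra_t=\int g\Big(\frac{x}{\eps^{1/4}t^{9/8}},\frac{k}{\eps^{1/2}t^{1/4}}\Big)W(t,x,k)\,dxdk.
\]
No average over the potential is taken here. We call $g$ an \emph{observable} if either $g\in C_c^\infty(\R^{2d})$, or $g$ is a continuous function of polynomial growth of $x$ alone or of $k$ alone. In the latter cases, $\la g\ra_t$ is an integral against $|\phi(t,x)|^2dx$ or $(2\pi)^{-d}|\hat\phi(t,k)|^2dk$.

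\begin{theorem}\label{thm:main}
Assume \eqref{eq:range}. Let $\phi_0$ be a Schwartz function, $g$ an observable, and $\eps_0>0$ any number. For all $\zeta,N>0$ there is a constant $C$ such that
\[
\PP\Big\{\sup_{t\ge t_0}\big|\la g\ra_t-\E g(\bar x,\bar k)\big|>\zeta\Big\}\le Ct_0^{-N}
\]
for all $\eps\in(0,\eps_0]$, $\ell\in(0,1]$ and $t_0\ge\max(C\eps^{-2},\ell^{-1})$.
\end{theorem}

\begin{corollary}\label{cor:fixed}
Under the same assumptions, fix any $\eps>0$ and $\ell\in(0,1]$. As $t\to\infty$, we have $\la g\ra_t\to\E g(\bar x,\bar k)$ almost surely and in $L^q(\Omega)$ for all $q<\infty$. In particular, in the same sense,
\begin{align*}
\frac1{t^{9/4}}\int|x|^2|\phi(t,x)|^2dx&\to\frac{256}{9}\,\frac{\Gamma(\frac{d+5}4)}{\Gamma(\frac d4)}\,\eps^{1/2}\sigma^{5/2}\Tr A,\\
\frac1{t^{s/2}}\|(-\Delta)^{s/2}\phi(t)\|_{L^2}^2&\to\frac{\Gamma(\frac{d+2s}4)}{\Gamma(\frac d4)}\,(4\eps\sigma)^{s},\qquad s>0.
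\end{align*}
For bounded observables, the almost sure convergence holds for all normalized $\phi_0\in L^2(\R^d)$ simultaneously.
\end{corollary}

The limit differs from those in~\cite{BKR,GR} in two ways. First, it is universal. The exponents do not depend on $\gamma$ and $\beta$, the initial condition is forgotten, and the medium enters only through $\sigma$ and $A$. Second, it is always deterministic: a single wave in a single realization of the medium fills out the whole law of $(\bar x,\bar k)$. A classical point particle cannot do this, and the proof uses the quantum recoil. If $\eps\to0$ and $\ell\ge\eps^2$, the theorem applies as soon as $\eps^2t\to\infty$, however slowly. It therefore begins where the kinetic regime ends, and has no upper restriction on time.

The growth rates $t^{1/2}$ for the energy and $t^{9/4}$ for the mean square displacement were predicted by Golubovi\'c, Feng and Zeng~\cite{GFZ}. Their covariance was smooth in time, and for such media the prediction was contested by Rosenbluth~\cite{Ro}; see~\cite{ADLP} for an account and for numerical results. It is known at a formal level that the exponents depend on the regularity of the potential in time~\cite{AWMN}. Corollary~\ref{cor:fixed} shows that the exponents of~\cite{GFZ} are the correct ones for the Markov media \eqref{eq:cov}. We do not treat potentials that are smooth in time. Nor do we treat $d=1$, where there is no angular diffusion. A Bessel process appears in the analysis by Soret and De Bi\`evre~\cite{SD} of a Markov chain model of classical stochastic acceleration.

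At fixed coupling, the averaged moments can be computed when the potential is white in time~\cite{JK,HKOS}. For Markov potentials with a spectral gap, the formalism of Pillet~\cite{Pi} leads to averaged results: diffusion on the lattice~\cite{KS}, and growth of the energy like $t^{1/2}$ on the circle~\cite{EKS}. For time-independent potentials, diffusion is derived at weak coupling up to times $\eps^{-2-c}$ in~\cite{ESY,BDH2}. We know of no earlier fixed coupling limit law in the continuum for a potential with a nonzero correlation time, even after averaging and with a spectral gap.

Our proof uses perturbed test functions, as in the derivations of radiative transport in~\cite{BPR,Go1}. The new point is the control of the errors for arbitrarily long times. We show that the time integral of a mean zero Heisenberg observable is of order $\sqrt t$ \emph{in the operator norm}, with a constant given by its $H^{-1}$ norm in the sense of Kipnis and Varadhan~\cite{KV}. This comes from the forward--backward martingale decomposition of Lyons and Zheng~\cite{LZ}, combined with a noncommutative martingale inequality of the type proved by Pisier and Xu~\cite{PX}. Black, Drogin and Hern\'andez~\cite{BDH1} used the noncommutative Khintchine inequality in a similar spirit to bound the terms of the Dyson series. In our estimate the propagator is the full one, and it is never expanded.

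Section~\ref{s:mart} contains the operator estimate. In Section~\ref{s:transport} we use it to show that a single realization of the wave satisfies a transport equation, up to a small error, on arbitrarily long time intervals. Section~\ref{s:scatt} analyzes the scattering operator of that equation, and Section~\ref{s:limit} completes the proof.

\section{The Heisenberg evolution and a martingale estimate}\label{s:mart}

\subsubsection*{The scales and the notation}

We work on a time interval $[0,T]$ with $T$ large, and define the frequency and length scales by
\begin{equation}\label{eq:scales}
T=\eps^{-2}K^4,\qquad L=\eps^{-2}K^{9/2}=TK^{1/2}.
\end{equation}
All estimates are uniform in the range $K\ge1$, $0<\eps\le\eps_0$, $T^{-1}\le\ell\le1$. In this range, $K$, $L$ and $\eps^{-1}$ are at most powers of $T$, and
\begin{equation}\label{eq:small}
\eps K^{-c}\le CT^{-c/4}\qquad\text{for }0<c\le2.
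\end{equation}
We say that an event has \emph{overwhelming probability} if its complement has probability $O(T^{-N})$ for every $N$. We write $Z\prec Z'$ if, for each $\zeta>0$, the inequality $Z\le T^\zeta Z'$ holds with overwhelming probability. The same notation is used for deterministic quantities, and is then uniform in their arguments. A quantity is \emph{negligible} if its size is $\prec T^{-N}$ for every $N$. The positive constants $C,c$ may change from line to line. We put $\la k\ra=(1+|k|^2)^{1/2}$, and use the polar coordinates $k=re$ and $p=\rho\omega$. For a scalar or operator valued function $Z$ and $1\le h\le K^4$, let
\[
\|Z\|_h=\sup\big\{\|Z(t)-Z(s)\|:\ s,t\in[0,T],\ |t-s|\le\eps^{-2}h\big\}.
\]

\begin{lemma}\label{lem:crude}
Almost surely, \eqref{eq:sch} has a unitary propagator $U(t)$ which preserves the Schwartz class. For all $j$ and $\alpha$ there is $C$ such that $\sup_{t\le T}\|\la x\ra^j\partial^\alpha\phi(t)\|_{L^2}$ is $O(T^C)$ in every $L^q(\Omega)$, $q<\infty$.
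\end{lemma}

{\bf Proof.}
Since $\nu$ is finite and compactly supported, the variables
\[
Z_m=\max_{|\alpha|\le m}\sup_{t\le T}\sup_x\la x\ra^{-1/2}|\partial^\alpha V(t,x)|
\]
are $O(T)$ in every $L^q(\Omega)$, by a union bound over unit cubes. Let $S_m=\sum_{j+|\alpha|\le m}T^{-j}\|\la x\ra^j\partial^\alpha\phi\|_{L^2}$, so that $S_m(0)\le C$. Commuting $\la x\ra^j\partial^\alpha$ with the equation and using the Cauchy--Schwarz inequality gives
\[
S_m'\le CT^{-1}S_m+CZ_mT^{1/2}(S_mS_{m-1})^{1/2}.
\]
By induction, $S_m\le C(1+Z_m)^{2m}T^{3m}$ on $[0,T]$. These bounds are uniform over smooth truncations of $V$ at large $|x|$. By the Duhamel formula, the truncated solutions converge in the Schwartz class. The same holds backward in time, and this constructs $U$.~$\Box$

\subsubsection*{The Weyl calculus}

Let $\Op(b)$ be the Weyl quantization of a symbol $b(x,k)$, so that $\la\phi(t),\Op(b)\phi(t)\ra=\int bW(t)$; see~\cite{Fo,Zw}. Its Hilbert--Schmidt norm is a multiple of $\|b\|_{L^2}$. By the Calder\'on--Vaillancourt theorem, its operator norm is bounded by the suprema of finitely many derivatives of $b$. We have the exact identities
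\begin{equation}\label{eq:comm}
i[-\tfrac12\Delta,\Op(b)]=\Op(k\cdot\nabla_xb),\qquad i[e^{ip\cdot x},\Op(b)]=\Op(e^{ip\cdot x}\dd_pb),
\end{equation}
where
\[
\dd_pb(x,k)=-i\big[b(x,k+\tfrac p2)-b(x,k-\tfrac p2)\big].
\]
For a symbol that may depend on time, we write $\HH_t[b]=U(t)^*\Op(b(t))U(t)$.

With $G(x,k)=\pi^{-d}\exp\{-|x|^2/T-T|k|^2\}$, the Husimi measure $m_t=(W(t)*G)\,dxdk$ is a probability measure, and $\|\Op(b*G)\|\le\sup|b|$. Since $G$ is even and $L\ge T$, Taylor's formula gives
\begin{equation}\label{eq:husimi}
\|\Op(b*G-b)\|\le\frac CT\max_{|\alpha|+|\alpha'|\le N_0}\sup\big|(L\partial_x)^\alpha\partial_k^{\alpha'}b\big|.
\end{equation}
Here and below, $N_0$ is a large integer depending only on $d$.

\subsubsection*{Random symbols}

A \emph{kernel} of order $n\le3$ is a deterministic function $F(\pp;x,k)$ of $\pp=(p_1,\dots,p_n)$, $|p_j|\le1$, such that $F(-\pp;\cdot)=\overline{F(\pp;\cdot)}$. We require that it be smooth in $(x,k)$, with bounded derivatives, and vanish outside a ball of radius $T^C$. Put $\g(\pp)=\sum_j\g(p_j)$ and
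\[
[F]_s^2=\max_{|\alpha|\le N_0}\sup_{x,k}\int|\partial^\alpha_{x,k}F(\pp;x,k)|^2\,\g(\pp)^s\,\nu^{\otimes n}(d\pp).
\]
As $\g$ is bounded on the support of $\nu$, we have $[F]_1\le C[F]_0\le C[F]_{-1}$ for $n\ge1$. Each kernel defines a real random symbol
\[
I_n(F)(t,x,k)=\eps^n\int e^{i(p_1+\dots+p_n)\cdot x}F(\pp;x,k):\!\tilde V(t,dp_1)\cdots\tilde V(t,dp_n)\!:,
\]
where the colons denote the Wick product~\cite{Ja}, and $I_0(F)=F$. The mode $\tilde V(t,dp)$ is an Ornstein--Uhlenbeck process with the rate $\g(p)$. Expanding the driving noise in an orthonormal basis, we obtain independent real Brownian motions $B_j$ and real symbols $b_j$, in the Wiener chaos of order $n-1$, such that
\begin{equation}\label{eq:OU}
dI_n(F)=-I_n(\g(\pp)F)\,dt+\sum_jb_j\,dB_j,\qquad \E\sum_j|\partial^\alpha b_j(t,x,k)|^2\le C\eps^{2n}[F]_1^2
\end{equation}
for $|\alpha|\le N_0$. The inequality is the It\^o isometry. Now apply the It\^o formula to the matrix elements between Schwartz functions, and use \eqref{eq:comm} and the product rule for Wick polynomials. This gives
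\begin{equation}\label{eq:ito}
d\HH_t[I_n(F)]=\HH_t[\cL I_n(F)]\,dt+dM^F(t),\qquad M^F(t)=\sum_j\int_0^t\HH_s[b_j]\,dB_j(s),
\end{equation}
with
\begin{equation}\label{eq:gen}
\begin{aligned}
\cL I_n(F)={}&I_n\Big(\big(ik\cdot(p_1+\dots+p_n)-\g(\pp)+k\cdot\nabla_x\big)F\Big)+I_{n+1}(\dd_{p_{n+1}}F)\\
&+\eps^2\sum_{j=1}^nI_{n-1}\Big(\int\dd_{-p_j}F\,\nu(dp_j)\Big).
\end{aligned}
\end{equation}

\subsubsection*{A bound on the time integrals}

The third estimate in the next lemma replaces the mixing assumptions that are usually made on the medium.

\begin{lemma}\label{lem:KV}
For a kernel $F$ of order $1\le n\le3$, and $1\le h\le K^4$, we have
\begin{align}
\sup_{t\le T}\|\HH_t[I_n(F)]\|&\prec\eps^n[F]_0,\label{eq:KV0}\\
\|M^F\|_h&\prec\eps^{n-1}h^{1/2}[F]_1,\label{eq:KV1}\\
\Big\|\int_0^{\,\cdot}\HH_s[I_n(F)]\,ds\Big\|_h&\prec\eps^{n-1}h^{1/2}[F]_{-1}.\label{eq:KV}
\end{align}
The same holds for kernels depending on two phase space points, with $U\otimes U$ in place of $U$.
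\end{lemma}

{\bf Proof.}
Let $q$ be a large even integer, and set $\tn{Z}_q=(\E\Tr|Z|^q)^{1/q}$. This norm dominates the $L^q(\Omega)$ norm of $\|Z\|$, and is unchanged under conjugation by any random unitary operator. Suppose that $b$ is a random symbol supported in a ball of radius $T^C$, with values in a Wiener chaos of order at most three. Then
\begin{equation}\label{eq:chaos}
\tn{\Op(b)}_q\le C_qT^{C/q}\max_{|\alpha|\le N_0}\sup_{x,k}\|\partial^\alpha b(x,k)\|_{L^2(\Omega)},
\end{equation}
with $C$ independent of $q$. Indeed, normalize the last factor to be one. The Calder\'on--Vaillancourt theorem, the embedding $W^{1,q}\subset L^\infty$ and hypercontractivity give $\E\|\Op(b)\|^q\le C_qT^C$. It remains to use $\Tr|Z|^q\le\|Z\|^{q-2}\|Z\|_{HS}^2$ and H\"older's inequality.

The time increments of $\partial^\alpha I_n(F)$ have $L^2(\Omega)$ norm at most $C\eps^n[F]_0|t-s|^{1/2}$. Hence \eqref{eq:KV0} follows from \eqref{eq:chaos}, Kolmogorov's criterion on unit time intervals, and Markov's inequality with $q$ large.

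Next, consider a martingale $dM=\sum_jG_jdB_j$, with $G_j$ adapted, self-adjoint and Hilbert--Schmidt, and $M(s)=0$. Young's inequality in an eigenbasis of $M$ shows that
\[
\Tr(M^lG_jM^{q-2-l}G_j)\le\Tr(M^{q-2}G_j^2),\qquad 0\le l\le q-2.
\]
The It\^o formula for $\Tr M^q$ and H\"older's inequality then yield
\[
\tn{M(t)}_q^2\le(q-1)\int_s^t\tn{\textstyle\sum_jG_j(s')^2}_{q/2}\,ds'.
\]
If $\xi_j$ are auxiliary independent standard Gaussians, then $\sum_j\Op(b_j)^2=\E_\xi\Op(\sum_j\xi_jb_j)^2$. The symbol $\sum_j\xi_jb_j$ lies in a chaos of order $n$. Thus \eqref{eq:OU} and \eqref{eq:chaos} give
\begin{equation}\label{eq:BDG}
\tn{M^F(t)-M^F(s)}_q\le C_qT^{C/q}\eps^n|t-s|^{1/2}[F]_1.
\end{equation}
We have used only that $U$ is unitary and adapted. Kolmogorov's criterion on intervals of length $\eps^{-2}h$ gives \eqref{eq:KV1}.

For \eqref{eq:KV}, assume first that $F$ vanishes where $\g(\pp)$ is small, and let $\Phi(t)=\Op(I_n(F/\g)(t))$. Fix $s<t$, put $J=\int_s^t\HH_{s'}[I_n(F)]ds'$, and take partitions $(t_i)$ of $[s,t]$ with mesh tending to zero. By \eqref{eq:OU}, we have, in probability,
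\begin{equation}\label{eq:left}
\sum_iU(t_i)^*\big(\Phi(t_{i+1})-\Phi(t_i)\big)U(t_i)\to-J+M^{F/\g}(t)-M^{F/\g}(s).
\end{equation}
The reversed field $V(t-\tau,\cdot)$ has the same law as $V(\tau,\cdot)$, and the unitary operators $U(t-\tau)U(t)^*$ are adapted to it. Let $\check M(\tau)$ be the martingale built as $M^{F/\g}$ is, but from the reversed field and these operators. Applying \eqref{eq:OU} to the reversed field, we get
\begin{equation}\label{eq:right}
\sum_iU(t_{i+1})^*\big(\Phi(t_{i+1})-\Phi(t_i)\big)U(t_{i+1})\to J-U(t)^*\check M(t-s)U(t).
\end{equation}
The process $\Phi$ is norm continuous, and $U(\cdot)\psi$ is Lipschitz in $L^2$ for every Schwartz function $\psi$. Hence the matrix elements of the sums in \eqref{eq:left} and \eqref{eq:right} between Schwartz functions have the same limits, and
\[
2J=M^{F/\g}(t)-M^{F/\g}(s)+U(t)^*\check M(t-s)U(t).
\]
Both martingales obey \eqref{eq:BDG}, and $[F/\g]_1=[F]_{-1}$. Therefore
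\[
\tn{J}_q\le C_qT^{C/q}\eps^n|t-s|^{1/2}[F]_{-1}.
\]
For a general $F$, apply this to $F1_{\{\g(\pp)>\lambda\}}$ and let $\lambda\to0$, using Fatou's lemma. Kolmogorov's criterion now gives \eqref{eq:KV}. The proof for $U\otimes U$ is identical.~$\Box$

\section{The transport equation on long time intervals}\label{s:transport}

To handle the slowest modes of the medium, we add a small artificial damping in the correctors. For a small fixed $\eta>0$, let
\[
\delta=T^{-\eta},\qquad \h(p)=\g(p)+|p|1_{\{|p|\le\delta\}}.
\]
We define the energy transfer, the cross-section and the scattering operator by
\begin{equation}\label{eq:Q}
E=k\cdot p+\frac{|p|^2}2,\qquad \Sigma(k,p)=\frac{2\h(p)}{\h(p)^2+E^2},\qquad \cQ u(k)=\int\Sigma(k,p)\big[u(k+p)-u(k)\big]\nu(dp),
\end{equation}
and set
\[
\cT=k\cdot\nabla_x+\eps^2\cQ.
\]
In this section, $\partial$ stands for any derivative $(L\partial_x)^\alpha\partial_k^{\alpha'}$, including the identity. A real smooth deterministic symbol $u$, depending on our parameters, is called \emph{admissible} if it is supported in $\{|x|\le\Lambda L,\ |k|\le\Lambda K\}$ for some $\Lambda\prec1$, and
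\begin{equation}\label{eq:adm}
|\partial u|\prec1,\qquad |\partial\,\dd_pu|\prec K^{-3}\la k\ra\big(|k\cdot p|+\la k\ra^{1/2}|p|\big)\quad\text{for }|p|\le1.
\end{equation}
Given the other conditions, the last one holds in two cases that we will need. The first is when $|\partial\nabla_ku|\prec K^{-3}\la k\ra^{3/2}$. The second is when $u$ has the form
\begin{equation}\label{eq:fK}
f^K(x,k)=f\Big(\frac xL,\frac{|k|^4}{K^4}\Big),
\end{equation}
with all derivatives of $f$ of size $\prec1$. This is because $|k+\frac p2|^4-|k-\frac p2|^4=(k\cdot p)(4|k|^2+|p|^2)$.

The defect in the transport equation is the operator
\[
\cE_u(t)=\HH_t[u*G]-\int_0^t\HH_s[(\cT u)*G]\,ds.
\]
Its expectation in the state $\phi(0)$ is
\[
\mathfrak{e}_u(t)=\int u\,dm_t-\int_0^t\!\!\int\cT u\,dm_s\,ds.
\]

\begin{proposition}\label{prop:transport}
There are $C,c,\eta_0>0$, depending only on $d,\gamma,\beta$, such that for $0<\eta\le\eta_0$, every admissible $u$, and $K\le h\le K^4$,
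\begin{equation}\label{eq:transport}
\|\cE_u\|_h\prec\delta^{-C}K^{-2}h^{1/2},\qquad \|\mathfrak{e}_u\|_h\prec\delta^{c}K^{-2}h^{1/2}.
\end{equation}
\end{proposition}

{\bf Proof.}
We show that $\cE_u$ is close in norm to a martingale, and then that the expectation of this martingale in the state $\phi(0)$ is small. The number of derivatives used depends only on $d$, so the exponents below do not depend on $u$ or $\eta$.

\subsubsection*{The correctors}

Define the kernels
\[
u_1(p)=\frac{\dd_pu}{\h(p)-ik\cdot p},\qquad u_2(p,q)=1_{\{|p|>\delta\}}\frac{\dd_qu_1(p)}{1-ik\cdot(p+q)}.
\]
A direct computation, using that $\nu$ is even, gives $\int\dd_{-p}u_1(p)\nu(dp)=\cQ u$. Hence \eqref{eq:gen} implies
\begin{equation}\label{eq:corr}
\cL\big(u+I_1(u_1)+I_2(u_2)\big)=\cT u+I_1(k\cdot\nabla_xu_1)+R_1+R_2,
\end{equation}
where
\begin{align*}
R_1={}&I_1\big(1_{\{|p|\le\delta\}}|p|\,u_1(p)\big)+I_2\big(1_{\{|p|\le\delta\}}\dd_qu_1(p)\big),\\
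R_2={}&I_2\big((1-\g(p)-\g(q)+k\cdot\nabla_x)u_2\big)+I_3\big(\dd_{q'}u_2(p,q)\big)\\
&+\eps^2I_1\Big(\int\dd_{-q}\big[u_2(p,q)+u_2(q,p)\big]\nu(dq)\Big).
\end{align*}
To estimate these terms, introduce
\[
\theta(k,\omega)=1+\frac{\la k\ra^{1/2}}{\la k\cdot\omega\ra}.
\]
This function changes by a bounded factor when $k$ is shifted by a bounded vector. Since $d\ge2$,
\begin{equation}\label{eq:theta}
\sup_k\int_{\Sph}\theta(k,\omega)^2d\omega<\infty.
\end{equation}
We have $\h(p)\ge|p|$ for $|p|\le\delta$, and $\h(p)\ge c\delta^C|p|$ for $\delta<|p|\le1$. It follows from \eqref{eq:adm} that
\begin{equation}\label{eq:u1}
|\partial u_1(p)|\prec K^{-3}\la k\ra\,\theta(k,\omega)\times\begin{cases}1,&|p|\le\delta,\\ \delta^{-C},&|p|>\delta.\end{cases}
\end{equation}
The same bound holds for $\dd_qu_1(p)$ with an extra factor $|q|$. Recall that $\nu(dp)\le C\rho^{1-2\gamma}d\rho\,d\omega$, and that $\la k\ra\prec K$ on the supports of all these kernels. We obtain $[u_1]_0\prec\delta^{-C}K^{-2}$, and
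\begin{align*}
\big[1_{\{|p|\le\delta\}}|p|u_1\big]_{-1}^2&\prec K^{-4}\delta^{4-2\gamma-2\beta},\\
\big[1_{\{|p|\le\delta\}}\dd_qu_1\big]_{-1}^2&\prec K^{-4}\delta^{2-2\gamma}\int\frac{|q|^2}{\g(q)}\nu(dq).
\end{align*}
By \eqref{eq:range} and \eqref{eq:KV}, the time integral of $\HH_t[R_1]$ is $\prec\delta^cK^{-2}h^{1/2}$ in the seminorm $\|\cdot\|_h$.

For the second corrector, we have
\begin{equation}\label{eq:u2}
|\partial u_2(p,q)|\prec J(k,p,q):=1_{\{|p|>\delta\}}\,\delta^{-C}K^{-3}\la k\ra\,\frac{\theta(k,\omega)\,|q|}{\la k\cdot(p+q)\ra}.
\end{equation}
The measure $|q|^2\g(q)^{-1}\nu(dq)$ is supported in the unit ball, and its density is in $L^s$ for some $s>1$. H\"older's inequality gives
\[
\sup_p\int\frac{|q|^2}{\g(q)}\frac{\nu(dq)}{\la k\cdot(p+q)\ra^2}\le C\la k\ra^{-c},\qquad 0<c<1.
\]
Also, $\g(p)^{-1}\le C\delta^{-C}\g(q)^{-1}$ when $|p|>\delta$. Thus, on the support of $u_2$,
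\[
\iint J^2\Big(\frac1{\g(p)}+\frac1{\g(q)}\Big)\nu(dp)\nu(dq)\prec\delta^{-C}K^{-4-c}.
\]
Consequently $u_2$ and the three kernels in $R_2$ all have $[\,\cdot\,]_{-1}\prec\delta^{-C}K^{-2-c}$. For the last of them, use the Cauchy--Schwarz inequality in $q$. By Lemma~\ref{lem:KV}, the martingale $M^{u_2}$ and the time integral of $\HH_t[R_2]$ are $\prec\delta^{-C}\eps K^{-c}\cdot K^{-2}h^{1/2}$ in $\|\cdot\|_h$.

The remaining terms are estimated directly. By \eqref{eq:KV0}, the operators $\HH_t[I_1(u_1)+I_2(u_2)]$ have norm $\prec\delta^{-C}\eps K^{-2}$, and the term $I_1(k\cdot\nabla_xu_1)$ contributes
\[
\prec\eps^{-2}h\cdot\frac KL\cdot\delta^{-C}\eps K^{-2}.
\]
As $K\le h\le K^4$, both are at most $\delta^{-C}\eps K^{-1/2}\cdot K^{-2}h^{1/2}$. Finally, \eqref{eq:u1} gives $|\partial\,\cT u|\prec\delta^{-C}\eps^2K^{-2}$. By \eqref{eq:husimi}, convolving $u$ and $\cT u$ with $G$ produces an error $\prec\delta^{-C}T^{-1/2}\cdot K^{-2}h^{1/2}$.

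In view of \eqref{eq:small}, all the losses $\delta^{-C}$ in these errors are absorbed if $\eta_0$ is small. We conclude from \eqref{eq:ito} and \eqref{eq:corr} that
\begin{equation}\label{eq:EM}
\|\cE_u-M^{u_1}\|_h\prec\delta^cK^{-2}h^{1/2}.
\end{equation}
Together with \eqref{eq:KV1}, this proves the first bound in \eqref{eq:transport}.

\subsubsection*{The self-averaging}

Consider the real martingale $M(t)=\la\phi(0),M^{u_1}(t)\phi(0)\ra$. For a symbol $b(x,x',k,k')$, write
\[
(b)_t=\la\phi(t)\otimes\phi(t),\Op(b)\,\phi(t)\otimes\phi(t)\ra.
\]
The quadratic variation of $M$ satisfies
\[
\frac{d\la M\ra}{dt}=2\eps^2\int\g(p)\big|\la\phi(t),\Op(e^{ip\cdot x}u_1(p))\phi(t)\ra\big|^2\nu(dp)=\eps^2(\Theta)_t,
\]
where
\[
\Theta=\int e^{ip\cdot(x-x')}w_p\,\nu(dp),\qquad w_p=2\g(p)\,u_1(p;x,k)\,\overline{u_1(p;x',k')}.
\]
Let $\cD=k\cdot\nabla_x+k'\cdot\nabla_{x'}$. For $0<\lambda<1$, set
\[
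\Xi=\int\frac{e^{ip\cdot(x-x')}w_p}{\lambda-ip\cdot(k-k')}\nu(dp),\qquad \Xi'=\int\frac{e^{ip\cdot(x-x')}\cD w_p}{\lambda-ip\cdot(k-k')}\nu(dp),
\]
so that
\begin{equation}\label{eq:Theta}
\Theta=\lambda\Xi-\cD\Xi+\Xi'.
\end{equation}
By \eqref{eq:theta} and \eqref{eq:u1}, the symbol $\Xi$ and its ordinary derivatives are $\prec(\lambda\delta)^{-C}K^{-4}$. For $\Xi'$ there is an extra factor $K/L=\eps^2K^{-7/2}$.

The equation for $\phi\otimes\phi$ gives
\[
\frac d{dt}(\Xi)_t=(\cD\Xi)_t+(I_1(F))_t,\qquad F(q)=\dd_q\Xi+e^{iq\cdot(x'-x)}\dd_q'\Xi,
\]
where $\dd'_q$ acts on $k'$. The kernel $F$ carries a factor $|q|$, so $[F]_{-1}\prec(\lambda\delta)^{-C}K^{-4}$. Lemma~\ref{lem:KV} for $U\otimes U$ implies
\begin{equation}\label{eq:DXi}
\Big\|\int_0^{\,\cdot}(\cD\Xi)_s\,ds\Big\|_h\prec(\lambda\delta)^{-C}K^{-4}h^{1/2}.
\end{equation}

The first term in \eqref{eq:Theta} is small in the operator norm:
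\begin{equation}\label{eq:schur}
\|\Op(\lambda\Xi)\|\prec\lambda^c\delta^{-C}K^{-4}.
\end{equation}
To see this, write $w_p=\int e^{i(\xi\cdot x+\xi'\cdot x')/L}\hat w_p(\xi,\xi',k,k')\,d\xi d\xi'$. By \eqref{eq:u1} and the support condition,
\[
|\hat w_p|\prec\delta^{-C}K^{-4}\la\xi\ra^{-d-1}\la\xi'\ra^{-d-1}\theta(k,\omega)\theta(k',\omega).
\]
For fixed $\xi,\xi',p$, the corresponding operator shifts the pair of momenta by $(p+\xi/L,-p+\xi'/L)$ and multiplies by the value of the symbol at the midpoint. We apply Schur's test to the integral in $p$, and then integrate in $\xi,\xi'$. This bounds the left side of \eqref{eq:schur}, in the sense of $\prec$, by
\[
\delta^{-C}K^{-4}\sup_{k,k',\pm}\int_{\Sph}\theta(k,\omega)\theta(k',\omega)\int_0^1\frac{\lambda\,\rho^{1-2\gamma}\,d\rho}{\lambda+\rho\,|\omega\cdot(k-k')\pm\rho|}\,d\omega.
\]
The term $\pm\rho$ is the recoil. Outside two intervals of length at most $2\lambda^{1/4}$, the denominator is at least $\lambda^{1/2}$. Since $\rho^{1-2\gamma}\in L^s(0,1)$ for some $s>1$, the inner integral is at most $C\lambda^c$, uniformly in $\omega,k,k'$. Now \eqref{eq:schur} follows from \eqref{eq:theta}.

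Combining \eqref{eq:Theta}--\eqref{eq:schur} and using $h\ge K$, we get
\[
\|\la M\ra\|_h\prec\delta^{-C}K^{-4}h\big(\lambda^c+\lambda^{-C}\eps^2K^{-1/2}\big).
\]
Choose $\lambda$ to be a small negative power of $T$, independent of $\eta$. By \eqref{eq:small}, the expression in the parentheses is then $O(T^{-c})$. After decreasing $\eta_0$, we have $\|\la M\ra\|_h\prec\delta^{2}K^{-4}h$. The exponential martingale inequality on intervals of length $\eps^{-2}h$ gives $\|M\|_h\prec\delta K^{-2}h^{1/2}$. With \eqref{eq:EM}, this proves the second bound in \eqref{eq:transport}.~$\Box$

\section{The scattering operator at high frequencies}\label{s:scatt}

This section is deterministic, and its constants do not depend on $\delta$.

\subsubsection*{The expansion of the cross-section}

\begin{lemma}\label{lem:Q}
(i) There is a smooth function $\bb$ on $\Sph$, with average $(d-2)\sigma^2$, such that
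\begin{equation}\label{eq:Emom}
\la k\ra^2\int\Sigma E\,d\nu=\bb(e)+O(\delta+\la k\ra^{-c}),\qquad \int\Sigma E^2\,d\nu=2\sigma^2+O(\delta+\la k\ra^{-c}).
\end{equation}
(ii) Suppose that $\psi(k)$ vanishes for $r\le2$, and that $|\partial_k^\alpha\psi|\le Z(k)r^{-|\alpha|}$ for $|\alpha|\le3$, where $Z$ changes by a bounded factor under unit shifts of $k$. Then $\cQ\psi=0$ for $r\le1$, and
\begin{equation}\label{eq:angular}
\cQ\psi=r^{-3}\cS\psi+O(Zr^{-4})\qquad\text{for }r\ge1.
\end{equation}
\end{lemma}

{\bf Proof.}
Since $|\Sigma E|\le1$ and $\Sigma E^2\le2\h$, we need only consider $r\ge1$. For a smooth function $w$ on the sphere, let
\[
\cC_w(z)=\int_{\Sph}\frac{w(\omega)\,d\omega}{e\cdot\omega-z}=\int_{-1}^1\frac{n_w(s)\,ds}{s-z},\qquad \Ip z>0.
\]
The density $n_w$ is integrable, and is smooth in $(-1,1)$. Hence $\cC_w$ and its derivatives extend to bounded continuous functions on $\{|\Rp z|\le1/2,\ \Ip z\ge0\}$, with $\Ip\cC_w(s)=\pi n_w(s)$ for real $s$. They are smooth in $e$, as one sees by rotating $w$. On the imaginary axis, $\Rp\cC_w=0$ if $w$ is even, and $\Ip\cC_w=0$ if $w$ is odd.

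Write $\nu(dp)=a_\rho(\omega)\rho^{1-2\gamma}d\rho\,d\omega$, and take
\[
z=-\frac{\rho}{2r}+\frac{i\h}{r\rho},\qquad |z|\le\frac C{r\rho}.
\]
Then $E-i\h=r\rho(e\cdot\omega-z)$, so that
\[
\int\Sigma\,w\,d\omega=\frac2{r\rho}\Ip\cC_w(z),\qquad \int\Sigma E\,w\,d\omega=\frac{2\h}{r\rho}\Rp\cC_w(z).
\]
We will use $\cC_w(z)=\cC_w(0)+O(|z|)$ and
\begin{equation}\label{eq:cauchy}
\cC_w(z)-\cC_w(i\Ip z)=-\frac\rho{2r}\Big(\cC_w'(0)+O\big(\min(1,|z|)\big)\Big).
\end{equation}
Note also that $\int_0^1\min(1,(r\rho)^{-1})\rho^{1-2\gamma}d\rho\le Cr^{-c}$, because $\gamma<1$.

Applying \eqref{eq:cauchy} to the even function $a_\rho$ gives the first formula in \eqref{eq:Emom}, with
\[
\bb(e)=-\int_0^1\mu\rho^{2\beta}\,\Rp\cC'_{a_\rho}(0)\,\rho^{1-2\gamma}d\rho.
\]
Averaging in $e$ replaces $n_{a_\rho}$ by $\int a_\rho\,d\omega$ times the probability density proportional to $(1-s^2)^{(d-3)/2}$. For that density, $\Rp\cC'(0)$ is the finite part of the integral of $s^{-2}$. In terms of the Beta function, it equals
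\[
\mathrm{B}\big(-\tfrac12,\tfrac{d-1}2\big)\big/\mathrm{B}\big(\tfrac12,\tfrac{d-1}2\big)=2-d.
\]
So the average of $\bb$ is $(d-2)\sigma^2$. The second formula in \eqref{eq:Emom} follows from $\Sigma E^2=2\h-\h^2\Sigma$ and the bound $\int\h^2\Sigma\,a_\rho\,d\omega\le C\min(1,(r\rho)^{-1})$.

For (ii), we take in turn $w=a_\rho\omega$, which is odd, $w=a_\rho\,\omega\otimes\omega$, and $w=a_\rho$. This gives
\[
\int\Sigma\,p\,d\nu=\dv D(k)+O(r^{-3}),\quad \int\Sigma\,p\otimes p\,d\nu=2D(k)+O(r^{-2}),\quad \int\Sigma|p|^3d\nu=O(r^{-1}).
\]
Here we used that, by \eqref{eq:D},
\[
D(k)=\frac\pi r\int_0^1n_{a_\rho\omega\otimes\omega}(0)\,\rho^{2-2\gamma}d\rho,\qquad \dv D(k)=-\frac\pi{r^2}\int_0^1n'_{a_\rho\omega}(0)\,\rho^{2-2\gamma}d\rho.
\]
Taylor's formula yields $\cQ\psi=\dv(D\nabla\psi)+O(Zr^{-4})$. Since $D(k)k=0$ and $D$ is homogeneous of degree $-1$, we have $\dv(D\nabla\psi)=r^{-3}\cS\psi$.~$\Box$

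\subsubsection*{The macroscopic test functions}

The generator of \eqref{eq:sde} is
\[
\cA f=16\sigma^2y\,\partial_y^2f+4d\sigma^2\partial_yf+y^{5/4}A:\nabla_x^2f.
\]
Let $\chi_0$ and $\chi_2$ be smooth solutions of
\[
-\cS\chi_0=\bb-(d-2)\sigma^2,\qquad -\cS\chi_2=e\otimes\chi-A.
\]
They exist because the right sides have average zero. Fix a smooth function $0\le\vartheta\le1$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. In the notation \eqref{eq:fK}, we associate with $f(x,y)$ the symbol $u[f]=f^K+\psi_1+\psi_2$, where
\[
\psi_1=\vartheta(r)\frac{r^4}{K^{9/2}}\,\chi(e)\cdot(\nabla_xf)^K,\qquad
\psi_2=\vartheta(r)\frac{r^3}{K^4}\Big[\chi_2(e):(y^{5/4}\nabla_x^2f)^K+4\chi_0(e)(\partial_yf)^K\Big].
\]
We will need growing test functions to control the moments. For an integer $n\ge0$, let $\Psi_n=(1+|x|^8+y^9)^n$, and consider the functions $f$ such that, for all $\alpha$ and $j$,
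\begin{equation}\label{eq:class}
|\partial_x^\alpha\partial_y^jf|\le C_{\alpha,j}\,\Psi_n\,\la y\ra^{-9|\alpha|/8-j},\qquad y\ge0.
\end{equation}
This class contains $\Psi_n$ itself and, for $n=0$, all of $C_c^\infty$.

\begin{lemma}\label{lem:test}
If $f$ satisfies \eqref{eq:class}, then $|u[f]-f^K|\le CK^{-1/2}\Psi_n^K$, and
\[
\big|T\,\cT u[f]-(\cA f)^K\big|\le C\big(\delta+K^{-1/2}+\la k\ra^{-c}\big)\Psi_n^K.
\]
If $f\in C_c^\infty$, then $u[f]$ is admissible. In general, $\Pi_\Lambda u[f]$ is admissible whenever $1\le\Lambda\prec1$, where
\[
\Pi_\Lambda(x,k)=\Big(1-\vartheta\Big(\frac{|x|}{\Lambda L}\Big)\Big)\Big(1-\vartheta\Big(\frac{r}{\Lambda K}\Big)\Big).
\]
\end{lemma}

{\bf Proof.}
We omit the superscript $K$, write $\Psi=\Psi_n$ and $y=r^4/K^4$, and let $\approx$ denote equality up to the claimed error. From \eqref{eq:class} we get $|\psi_1|\le CK^{-1/2}\Psi$ and $|\psi_2|\le CK^{-1}\Psi$, and also
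\[
|\partial_k^\alpha\psi_1|\le CK^{-9/2}r^{4-|\alpha|}\Psi,\qquad |\partial_k^\alpha\psi_2|\le CK^{-4}r^{3-|\alpha|}\Psi.
\]
These bounds persist under $L\partial_x$. They prove the first claim and, by the two criteria stated after \eqref{eq:adm}, the admissibility.

We have $T\cT=K^{-1/2}k\cdot(L\nabla_x)+K^4\cQ$. Expand $f$ to the second order in $y$, using $|k+p|^4-r^4=4r^2E+4E^2$, $|E|\le C\la k\ra$ and $\Sigma E^2\le C$. By \eqref{eq:Emom},
\[
K^4\cQ f\approx(4\bb(e)+8\sigma^2)\,\partial_yf+16\sigma^2y\,\partial_y^2f.
\]
The terms containing $E^3$ and higher powers are bounded by $C(K^{-4}\la k\ra^3\la y\ra^{-2}+K^{-8}\la k\ra^7\la y\ra^{-3})\Psi$, which is at most $C\Psi/K$. Next, \eqref{eq:angular} gives
\begin{align*}
K^4\cQ\psi_1&\approx-K^{-1/2}k\cdot\nabla_xf,\\
K^4\cQ\psi_2&\approx-y^{5/4}(e\otimes\chi-A):\nabla_x^2f-4\big(\bb(e)-(d-2)\sigma^2\big)\partial_yf.
\end{align*}
The first line cancels the transport term of $f$. The transport term of $\psi_1$ is $\approx y^{5/4}e\otimes\chi:\nabla_x^2f$, and that of $\psi_2$ is $O(K^{-1/2}\Psi)$. The sum of all these terms is $\approx\cA f$.~$\Box$

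\subsubsection*{A Lyapunov function}

The error in Lemma~\ref{lem:test} is not small at bounded frequencies. This matters, since the wave starts there, and since $Y$ returns to zero when $d<4$. The next lemma will show that the wave spends only a vanishing fraction of the time at such frequencies.

\begin{lemma}\label{lem:lyap}
There are $C,c>0$ and functions $b_R\in C_c^\infty(\R^d)$, $R\ge1$, such that for all sufficiently small $\delta$ and all $R\ge1$,
\[
\cQ b_R\ge c\,1_{\{r\le R\}}-C\,1_{\{R<r\le4R\}}.
\]
\end{lemma}

{\bf Proof.}
Let $v=1+r^2$. A jump by $p$ changes $v$ by $2E$. We will choose a large $M$, then a large $r_0$, and put $S=3(1+9r_0^2)$. Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(v)=v^M(v+S)^{1-M}$. Then
\[
\frac{v\Phi''(v)}{\Phi'(v)}=1+\frac{(M-1)S}{v+S},
\]
which is at least $1$ everywhere and at least $M/2$ for $v\le S$. Moreover, $|\Phi^{(j+1)}|\le C_{M,j}v^{-j}\Phi'$ uniformly in $S$. Set
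\[
b=\Phi(v)+2\vartheta\Big(\frac r{r_0}\Big)r^3\,\frac{\Phi'(v)}v\,\chi_0(e).
\]

For $r\le r_0$, only the first term contributes to $\cQ b$. Here $v+2E\le3v\le S$, and $\Phi''\ge M\Phi'(v)/(6v)$ on $[v,3v]$. By the convexity of $\Phi$ and \eqref{eq:Emom},
\[
\cQ b\ge\frac{\Phi'(v)}v\Big(-C+\frac M3\int_{\{E>0\}}\Sigma E^2d\nu\Big),
\]
with $C$ independent of $M$ and $r_0$. The integral is bounded below uniformly in $k$ and $\delta$. Indeed, $\Sigma E^2$ increases with $E>0$, and $E\ge|p|^2/2$ on a half-space. So the expression in the parentheses is at least $1$ if $M$ is large.

For $r\ge r_0$, Taylor's formula and Lemma~\ref{lem:Q} give, with $\vartheta=\vartheta(r/r_0)$,
\[
\cQ b=\frac{\Phi'(v)}v\Big(4\sigma^2\frac{v\Phi''}{\Phi'}+2(1-\vartheta)\bb(e)+2\vartheta(d-2)\sigma^2+O_M(\delta+r_0^{-c})\Big).
\]
The first three terms add up to at least $4\sigma^2$. For $r\ge3r_0$ this holds because $\vartheta=1$, and for $r\le3r_0$ because $v\le S$ and $M$ is large. Take $r_0$ large and $\delta$ small. Since $\Phi'(v)/v$ is bounded below for $v\ge1$, we get $\cQ b\ge c>0$ everywhere.

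Now let $b_R=(1-\vartheta(r/R))b$. Then $\cQ b_R=\cQ b$ for $r\le R$, and $\cQ b_R=0$ for $r\ge4R$. The first part of $b_R$ is a function of $v$ whose first two derivatives are $O(v)$ and $O(1)$, uniformly in $R$. The second part satisfies the assumptions of Lemma~\ref{lem:Q}(ii) with $Z=C\la k\ra^3$. Hence $|\cQ b_R|\le C$.~$\Box$

\section{The long time limit}\label{s:limit}

\subsubsection*{The tails of the solution}

We first use the operator bound in Proposition~\ref{prop:transport} to show that a negligible amount of mass travels much beyond the expected scales.

\begin{lemma}\label{lem:tails}
For all $\zeta,n>0$, the following quantity is negligible:
\[
\sup_{t\le T}\int_{\{|x|>T^\zeta L\}\cup\{|k|>T^\zeta K\}}(1+|x|+|k|)^n\,dm_t.
\]
\end{lemma}

{\bf Proof.}
Fix a small $\zeta>0$. Assume for the moment that $K\ge T^\zeta$, and consider only the times in $[0,T^{1-\zeta}]$. A \emph{cut-off} is a smooth function $f(x,y)$ that is constant outside a compact set. For a cut-off $f_j$, write $F_j(t)=\HH_t[f_j^K]$. Apply Proposition~\ref{prop:transport} and Lemma~\ref{lem:test}, with $h=K^4T^{-\zeta}$ and with $\eta$ small in terms of $\zeta$. Together with \eqref{eq:husimi}, they give
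\begin{equation}\label{eq:slow}
\sup_{s,t}\|F_j(t)-F_j(s)\|\prec K^{-1/2}+T^{-\zeta}+\delta^{-C}T^{-\zeta/2}\prec T^{-\zeta/4}.
\end{equation}
In addition, $\dot F_j(t)=\HH_t[k\cdot\nabla_xf_j^K+I_1(\dd_pf_j^K)]$ has norm $\prec K^{-1}\le T^{-\zeta}$, uniformly in $t$.

We use the following standard fact. Let $b,b'$ be symbols with all derivatives $\prec1$, whose supports are at distance at least $cT^\zeta$, and one of which is supported in a ball of radius $T^C$. Then $\Op(b)\Op(b')$ is negligible. Indeed, integration by parts in the Moyal product bounds its symbol at $z=(x,k)$, in the sense of $\prec$, by the integral of $\la z-z_1\ra^{-N}\la z-z_2\ra^{-N}$ over the two supports. This bound is negligible in $L^2$ as $N$ is arbitrary.

Let $P(\tau)$ be the statement that
\[
N_\tau(f_1,f_0):=\sup_{0\le t-s\le\tau}\|F_1(t)F_0(s)\|
\]
is negligible for all cut-offs $f_0,f_1$ with disjoint supports. Given such a pair, choose a cut-off $f_2$ that equals one near the support of $f_1$ and has support disjoint from that of $f_0$. By the fact above, $F_1(s)F_0(s)$ and $\dot F_1(t)(1-F_2(t))$ are negligible, uniformly in time. Integrating $\dot F_1(t)F_0(s)$, we find that
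\[
N_1(f_1,f_0)\prec T^{-\zeta}N_1(f_2,f_0)+T^{-N}
\]
for any $N$. We may repeat this with $f_2$ in place of $f_1$, any fixed number of times. Since $N_1\le C$ for each pair, $P(1)$ follows.

Suppose now that $P(\tau)$ holds, and let $\tau'=\tau T^{\zeta/8}$. If $t-s\le\tau'$, split $[s,t]$ into at most $2T^{\zeta/8}$ intervals $[t_i,t_{i+1}]$ of length at most $\tau$. By $P(\tau)$ for the pair $f_1$, $1-f_2$, we have, up to a negligible error,
\[
F_1(t)F_0(s)=\sum_i\big(F_1(t_{i+1})-F_1(t_i)\big)F_2(t_i)F_0(s).
\]
Hence \eqref{eq:slow} gives $N_{\tau'}(f_1,f_0)\prec T^{-\zeta/8}N_{\tau'}(f_2,f_0)+T^{-N}$, and iteration proves $P(\tau')$. After finitely many steps we reach $P(T^{1-\zeta})$.

Take $f_0=1$ near the origin, and $f_1=1$ outside the unit ball, with disjoint supports. Since $\phi_0$ is a Schwartz function, and $\ell L$ and $K/\ell$ are at least $T^{\zeta/2}$, the vector $(1-F_0(0))\phi(0)$ is negligible. Therefore so is $\Op(f_1^K)\phi(t)$. The symbols $\vartheta(|x|/L)$ and $\vartheta(|k|/K)$ have supports separated from that of $1-f_1^K$. We conclude that the mass of $\phi(t)$ in $\{|x|\ge3L\}$, and that of $\hat\phi(t)$ in $\{|k|\ge3K\}$, are negligible uniformly in $t\le T^{1-\zeta}$.

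For a general $K\ge1$ and a small $\zeta_1>0$, apply this conclusion to the scales
\[
K'=KT^{\zeta_1},\qquad T'=T^{1+4\zeta_1},\qquad L'=LT^{9\zeta_1/2},
\]
with $\zeta=\zeta_1/(1+4\zeta_1)$. Then $K'\ge(T')^\zeta$ and $(T')^{1-\zeta}\ge T$. The marginals of $m_t$ are the position and momentum distributions of $\phi(t)$, convolved with Gaussians of widths $T^{1/2}$ and $T^{-1/2}$. As $\zeta_1$ is arbitrary, this proves the lemma without the polynomial weight. The weight is restored by the Cauchy--Schwarz inequality and Lemma~\ref{lem:crude}.~$\Box$

\medskip
By a diagonal argument, there is a deterministic $\Lambda=\Lambda(T)$, with $1\le\Lambda\prec1$, such that Lemma~\ref{lem:tails} holds for all $n$ with $\Lambda$ in place of $T^\zeta$. From now on we fix $\eta=\eta_0$. Suppose that $\Pi_\Lambda u$ is admissible, and that $u$ and $\nabla u$ are bounded by $T^C(1+|x|+|k|)^C$. Then $\mathfrak{e}_u-\mathfrak{e}_{\Pi_\Lambda u}$ is negligible, so Proposition~\ref{prop:transport} shows that
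\begin{equation}\label{eq:good}
\|\mathfrak{e}_u\|_h\le T^{-c}K^{-2}h^{1/2}
\end{equation}
with overwhelming probability.

\subsubsection*{Reduction to a deterministic statement}

{\bf Proof of Theorem~\ref{thm:main}.}
We use \eqref{eq:good} for a countable list of test functions. With $h=K^4$, these are
\begin{itemize}
\item[(a)] $u[\Psi_n]$, $n=1,2,\dots$;
\item[(b)] $K^{-4}b_R$, $R=1,2,\dots$;
\item[(c)] $u[f]$, with $f$ in a countable dense subset of $C_c^\infty(\R^{d+1})$.
\end{itemize}
With $h=K^3$, we use
\begin{itemize}
\item[(d)] $K^{-1/2}v(x/L,r/K)w(e)$, with $v$ in a countable dense subset of $C_c^\infty(\R^d\times(0,\infty))$, and $w$ in a basis of real eigenfunctions of $\cS$.
\end{itemize}
After multiplication by $\Pi_\Lambda$, the functions (a) and (c) are admissible by Lemma~\ref{lem:test}, and (b) and (d) by the first criterion after \eqref{eq:adm}. Let $\Omega_j$ be the event that \eqref{eq:good} holds for the first $j$ members of the list. For each $j$ it has overwhelming probability.

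We claim that, given $g$ and $\zeta$, there is $j$ such that
\begin{equation}\label{eq:claim}
\sup_{T/2\le t\le T}\big|\la g\ra_t-\E g(\bar x,\bar k)\big|\le\zeta\qquad\text{on }\Omega_j,\text{ whenever }K\ge j.
\end{equation}
The theorem then follows from a union bound over $T=2t_0,4t_0,\dots$.

If \eqref{eq:claim} fails, then for each $j$ there are parameters with $K\ge j$, a realization in $\Omega_j$, and a time $t_*\in[T/2,T]$ at which the difference exceeds $\zeta$. Along this sequence $K,T\to\infty$ and $\delta\to0$, and each of the bounds \eqref{eq:good} eventually holds. All limits below are taken along subsequences of this sequence, and we omit the index. We may assume that $t_*/T\to\tau_*\in[1/2,1]$. It suffices to show that $\la g\ra_{t_*}\to\E g(\bar x,\bar k)$.

\subsubsection*{The position and the energy}

By Lemma~\ref{lem:test}, for large $K$ we have $\frac12\Psi_n^K\le u[\Psi_n]\le2\Psi_n^K$ and $|T\cT u[\Psi_n]|\le C\Psi_n^K$. Also, $\int\Psi_n^Kdm_0\le C$. The test functions (a) and Gronwall's inequality give
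\begin{equation}\label{eq:mom}
\limsup\ \sup_{t\le T}\int\Psi_n^K\,dm_t<\infty\qquad\text{for every }n.
\end{equation}

Next, let $\mathfrak{p}(R)=T^{-1}\int_0^Tm_t\{|k|\le R\}dt$. For the test functions (b), we have $T\cT(K^{-4}b_R)=\cQ b_R$, while $K^{-4}b_R\to0$ uniformly. Lemma~\ref{lem:lyap} implies
\[
c\,\mathfrak{p}(R)\le C\big(\mathfrak{p}(4R)-\mathfrak{p}(R)\big)+o(1),
\]
so that $\limsup\mathfrak{p}(R)\le\frac C{C+c}\limsup\mathfrak{p}(4R)$. The constants do not depend on $R$, and $\mathfrak{p}\le1$. By iteration,
\begin{equation}\label{eq:low}
\mathfrak{p}(R)\to0\qquad\text{for every }R.
\end{equation}

For $0\le\tau\le1$, let $\bar m_\tau$ be the image of $m_{\tau T}$ under the map $(x,k)\mapsto(x/L,|k|^4/K^4)$. Since $\ell L\ge K^{1/2}$, the measure $\bar m_0$ converges to the point mass at the origin. For the test functions (c), Lemma~\ref{lem:test} and \eqref{eq:low} give
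\[
\int f\,d\bar m_\tau=\int f\,d\bar m_0+\int_0^\tau\!\!\int\cA f\,d\bar m_{\tau'}\,d\tau'+o(1),
\]
uniformly in $\tau$. By \eqref{eq:mom} and the Arzel\`a--Ascoli argument, a subsequence of $\bar m_\tau$ converges weakly, uniformly in $\tau$. The limit is a weakly continuous family of probability measures on $\{y\ge0\}$ with bounded moments. It starts from the origin, and solves the Fokker--Planck equation of $\cA$ against all $f\in C_c^\infty(\R^{d+1})$.

We now use the superposition principle~\cite[Theorem 2.5]{Tr}. It states that a weakly continuous probability solution of a Fokker--Planck equation, against which the coefficients are integrable in space and time, is the family of marginals of a solution of the corresponding martingale problem. The integrability follows from \eqref{eq:mom}. In our case, such a process is a weak solution of \eqref{eq:sde}. Pathwise uniqueness holds for $Y$ by the Yamada--Watanabe theorem~\cite[Chapter IX]{RY}, and $X$ is then determined by $Y$ and $B'$. So the limit at time $\tau$ is the law of $(X_\tau,Y_\tau)$.

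\subsubsection*{The direction of the momentum}

Let $\cS w=-\lambda w$ with $\lambda>0$. We look backward from $t_*$ on the time scale of the angular diffusion. For $0\le s\le K/2$, define signed measures $\varrho_s$ on $\R^d\times(0,\infty)$ by
\[
\int v\,d\varrho_s=\int v\Big(\frac xL,\frac rK\Big)w(e)\,dm_{t_*-s\eps^{-2}K^3}.
\]
Their total variations are at most $\sup|w|$. By \eqref{eq:angular},
\[
\eps^{-2}K^3\,\cT\Big[v\Big(\frac xL,\frac rK\Big)w(e)\Big]=-\lambda\Big(\frac Kr\Big)^3v\Big(\frac xL,\frac rK\Big)w(e)+O(K^{-1/2}).
\]
For the test functions (d), the right side of \eqref{eq:good} is $T^{-c}K^{-1/2}$. Therefore
\[
\int v\,d\varrho_s=\int v\,d\varrho_0+\lambda\int_0^s\!\!\int r^{-3}v(x,r)\,d\varrho_{s'}\,ds'+o(1),
\]
locally uniformly in $s$. A subsequence of $\varrho_s$ converges vaguely for all $s\ge0$, and the limit solves $\partial_s\varrho_s=\lambda r^{-3}\varrho_s$. Hence $\varrho_0=e^{-\lambda s/r^3}\varrho_s$ in the limit. Letting $s\to\infty$, we find $\varrho_0=0$.

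This holds for every nonconstant $w$ in the basis, and $Y_{\tau_*}>0$ almost surely. So the direction is asymptotically uniform and independent of the position and the energy. The law of $(x/L,k/K)$ under $m_{t_*}$ thus converges to the law of $(X_{\tau_*},Y_{\tau_*}^{1/4}\bar e)$. By the scaling of \eqref{eq:sde}, this is the law of $(\tau_*^{9/8}\bar x,\tau_*^{1/4}\bar k)$.

It remains to remove the convolution with $G$. For $g\in C_c^\infty$, use \eqref{eq:husimi}. For $g$ depending on one variable, note that the widths $T^{1/2}/L$ and $T^{-1/2}/K$ of the rescaled Gaussians tend to zero, and that \eqref{eq:mom} gives the uniform integrability. Since $L=\eps^{1/4}T^{9/8}$ and $K=\eps^{1/2}T^{1/4}$, we obtain $\la g\ra_{t_*}\to\E g(\bar x,\bar k)$. This proves \eqref{eq:claim}, and the theorem.~$\Box$

\medskip
{\bf Proof of Corollary~\ref{cor:fixed}.}
The almost sure convergence follows by letting $t_0\to\infty$ in Theorem~\ref{thm:main}. By Lemma~\ref{lem:crude}, all moments of $\la g\ra_t$ grow at most polynomially in $t$, while the exceptional events have probability $O(t^{-N})$. This gives the convergence in $L^q(\Omega)$.

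The variable $Y_\tau$ has the Gamma distribution with shape $d/4$ and scale $16\sigma^2\tau$. Thus
\[
\E Y_\tau^s=(16\sigma^2\tau)^s\,\frac{\Gamma(s+\frac d4)}{\Gamma(\frac d4)},\qquad \E|\bar k|^{2s}=\E Y_1^{s/2},\qquad \E|\bar x|^2=2\Tr A\int_0^1\E Y_\tau^{5/4}d\tau,
\]
which gives the two constants. Finally, for a bounded observable, $\la g\ra_t$ is a quadratic form in $\phi_0\in L^2$ that is bounded uniformly in $t\ge1$ and in the realization. The convergence for a countable dense set of Schwartz data therefore implies it for all data.~$\Box$

\end{document}
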